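\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propo}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{hypo}[thm]{Hypothesis}

\def\reals{{\mathbb R}}
\def\E{{\mathbb E}}
\def\prob{{\mathbb P}}
\def\normal{{\sf N}}
\def\mmse{{\sf mmse}}
\def\T{{\sf T}}
\def\K{{\sf K}}
\def\R{{\sf R}}
\def\cC{{\cal C}}
\def\cH{{\cal H}}
\def\cQ{{\cal Q}}
\def\cT{{\cal T}}
\def\hx{\widehat{x}}
\def\hu{\widehat{u}}
\def\htheta{\widehat{\theta}}
\def\ve{\varepsilon}
\def\de{{\rm d}}
\def\sIn{{\rm in}}
\def\sOut{{\rm out}}
\def\Var{{\rm Var}}
\def\Tr{{\rm Tr}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{The Computational Limit of Compressed Sensing\\ with Gaussian Matrices, via Average-Case Reduction}
\author{Claude}
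\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
With spatially coupled sensing matrices, a signal with i.i.d.\ entries can be reconstructed efficiently at any undersampling rate above its R\'enyi information dimension. With i.i.d.\ Gaussian matrices the best known noise-robust algorithm, Bayes approximate message passing (AMP), often needs many more measurements. It has long been conjectured that no efficient algorithm improves on AMP.

We derive this conjecture from one qualitative hypothesis: noisy single-index models of generative exponent at least three cannot be learned from linearly many samples in subexponential time. The hypothesis involves no signal structure and no threshold. It implies that, for every prior with finite variance, every undersampling rate and every positive noise level, no algorithm running in time $e^{o(n)}$ has mean square error below the state evolution fixed point. In particular, the threshold for efficient stable reconstruction is exactly $\sup_s s\cdot\mmse(s)$.

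The same lower bound holds for all noisy generalized linear models with a Gaussian-smoothed prior. For this class we also prove the converse, so that the optimality of AMP is equivalent to the hypothesis.
\end{abstract}

\section{Introduction and main results}

\subsection{Background and contributions}

A vector $x\in\reals^n$ with i.i.d.\ entries of law $p_X$ is observed through
\begin{equation}\label{eq:linear}
y=Ax+\sigma w\,,\qquad A\in\reals^{m\times n},\quad w\sim\normal(0,I_m),\quad m/n\to\delta\,.
\end{equation}
How small can $\delta$ be, if we want an efficient algorithm whose error vanishes with $\sigma$?

Wu and Verd\'u \cite{WV10,WV12} settled the question without the efficiency requirement. For mixtures of discrete and absolutely continuous laws, the critical rate is the information dimension $d(p_X)$, and matrices with i.i.d.\ Gaussian entries attain it. Following a proposal of Krzakala et al.\ \cite{KMS12}, Donoho, Javanmard and Montanari \cite{DJM13} proved that the same rate is attained efficiently. They apply approximate message passing (AMP) \cite{DMM09} to a band-diagonal, or \emph{spatially coupled}, matrix.

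The motivation for spatial coupling is that AMP stalls on i.i.d.\ matrices. Let $\mmse(s)$ be the minimum mean square error for estimating $X\sim p_X$ from $\sqrt s\,X+Z$, with $Z\sim\normal(0,1)$. Then AMP requires $\delta$ to exceed
\begin{equation}\label{eq:tdelta}
\tilde\delta(p_X)\equiv\sup_{s\ge0}\ s\cdot\mmse(s)\,,
\end{equation}
see \cite[Section 3]{DJM13}. The interval $d(p_X)<\delta<\tilde\delta(p_X)$ is called the hard phase. Is it hard for AMP only, or for every algorithm?

A central conjecture in this area asserts that AMP achieves the smallest error of any efficient algorithm, for every prior, rate and noise level. See \cite{KMS12,BKM19} and \cite[Conjecture 1.1]{CM22}. The rigorous evidence for it concerns restricted families of algorithms. This paper addresses general algorithms, and makes the following contributions.

\begin{description}
\item[A reduction.] Suppose that a subexponential algorithm improves on the AMP fixed point by a constant, for even one choice of $(p_X,\delta,\sigma)$. We turn it into a subexponential algorithm that learns a noisy single-index model of generative exponent at least three from $O(d)$ samples in dimension $d$. The known polynomial-time methods for such models need at least of order $d^{3/2}$ samples.
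\item[The exact limit.] If no such learning algorithm exists, then state evolution gives the optimal error, and (\ref{eq:tdelta}) gives the optimal rate. The gain from spatial coupling cannot then be reproduced on i.i.d.\ Gaussian matrices by any decoder short of exponential time.
\item[An equivalence.] The reduction extends to nonlinear measurements. In that setting, the hardness hypothesis is itself a degenerate instance of the AMP conjecture. We obtain an unconditional theorem: this instance implies all the others.
\end{description}

The rest of this section states and discusses the results. Section~\ref{sec:Construction} constructs the reduction, and Section~\ref{sec:Lemmas} deduces the theorems from five lemmas. The two principal lemmas are proved in Sections~\ref{sec:Cond} and~\ref{sec:Plant}, and the others in the appendices.

\subsection{Formal statement of the results}

A \emph{subexponential algorithm} is a sequence of randomized Boolean circuits of size $e^{o(n)}$, where $n$ is the dimension of the unknown vector. Each circuit reads finitely many binary digits of its real inputs. Every randomized algorithm with running time $e^{o(n)}$ is of this form.

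\begin{definition}
A \emph{generalized linear model} consists of a prior $p_X$ with $\rho\equiv\E X^2<\infty$, constants $\delta,\sigma>0$, and a Markov kernel $P$ on $\reals$. We draw $x_i\sim p_X$, $A_{ai}\sim\normal(0,1/n)$ and $w_a\sim\normal(0,1)$ independently, with $m/n\to\delta$. We observe $A$ and $y$, where
\[
\zeta=Ax+\sigma w\,,\qquad y_a\sim P(\,\cdot\,|\zeta_a)\quad\mbox{independently.}
\]
The model is \emph{linear} if $y=\zeta$. It is \emph{smooth} if $p_X$ is the law of $X_0+\beta Z$ for some $\beta>0$, with $Z\sim\normal(0,1)$ independent of $X_0$.
\end{definition}

For $\psi\in[0,\rho]$ put $V=\sigma^2+\psi$. Let $\Omega\sim\normal(0,\rho-\psi)$, $\zeta=\Omega+\sqrt V Z$ and $Y\sim P(\,\cdot\,|\zeta)$. The \emph{state evolution map} is
\begin{equation}\label{eq:SE}
\T(\psi)=\mmse\big(\delta J(\psi)\big)\,,\qquad J(\psi)=V^{-2}\,\E\big\{\E[\zeta-\Omega\,|\,\Omega,Y]^2\big\}\,.
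\end{equation}
In the linear model $J(\psi)=1/(\sigma^2+\psi)$. With the convention $\sup\emptyset=0$, define
\[
\psi_*\equiv\sup\big\{\psi\in[0,\rho]:\ \T(\psi)>\psi\big\}\,.
\]
The error of Bayes AMP converges to the largest fixed point of $\T$ \cite{BM11,Ran11,JM13}. In the linear model this fixed point equals $\psi_*$, except for the at most countably many $\delta$ at which the graph of $\T$ touches the diagonal from below. In any model, an arbitrarily weak Gaussian side observation of $x$ lets state evolution pass such points and reach $\psi_*$. The open question is the lower bound.

\begin{definition}
\emph{AMP is optimal} for a model if, for every subexponential algorithm $\hx=\hx(A,y)$ and every $\ve>0$,
\[
\lim_{n\to\infty}\prob\Big\{\min_{c\in\reals}\frac1n\|c\,\hx-x\|^2\le\psi_*-\ve\Big\}=0\,.
\]
\end{definition}

The minimum over $c$ strengthens the statement, and keeps it meaningful when the sign of $x$ is not identifiable. We next describe the problem from which we reduce.

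\begin{definition}
A \emph{noisy single-index model} consists of $r\in(0,1)$ and a Markov kernel $P$. Given $\theta$ uniform on the unit sphere of $\reals^d$, a sample $(a,\ell)$ is generated as
\[
a\sim\normal(0,I_d)\,,\qquad \zeta=r\<a,\theta\>+\sqrt{1-r^2}\,Z\,,\qquad \ell\sim P(\,\cdot\,|\zeta)\,.
\]
The model has \emph{generative exponent at least three} if $\E[\zeta|\ell]=0$ and $\E[\zeta^2|\ell]=1$ almost surely.
\end{definition}

\begin{hypo}\label{hyp}
Fix a noisy single-index model of generative exponent at least three, and $\alpha<\infty$. If a subexponential algorithm computes a unit vector $\htheta$ from $\lfloor\alpha d\rfloor$ independent samples, then $\<\htheta,\theta\>\to0$ in probability as $d\to\infty$.
\end{hypo}

Our first result concerns compressed sensing.

\begin{thm}\label{thm:CS}
Assume Hypothesis \ref{hyp}. Then AMP is optimal for the linear model, for every $p_X$ with finite second moment, every $\delta>0$ and every $\sigma>0$.
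\end{thm}

It is a consequence of the second, which is unconditional.

\begin{thm}\label{thm:Equiv}
Hypothesis \ref{hyp} holds if and only if AMP is optimal for every smooth generalized linear model.
\end{thm}

The small-noise limit answers the question we started from.

\begin{coro}\label{coro}
Assume Hypothesis \ref{hyp}, and consider the linear model with $\delta<\tilde\delta(p_X)$. There is $c=c(p_X,\delta)>0$ such that, for every $\sigma>0$, every subexponential algorithm satisfies $\|\hx-x\|^2\ge cn$ with probability tending to one.
\end{coro}

This is sharp. If $\delta>\tilde\delta$, then $\T(\psi)\le(\tilde\delta/\delta)(\sigma^2+\psi)$, and AMP has error $O(\sigma^2)$.

\subsection{Discussion}

{\bf Example 1 (Bernoulli--Gaussian signal).} Let $p_X=0.6\,\delta_0+0.4\,\normal(0,1)$. Numerically, $\tilde\delta(p_X)\approx0.59$ \cite{KMS12}. Take $0.4<\delta<\tilde\delta(p_X)$. Stable reconstruction takes polynomial time with a spatially coupled matrix \cite{DJM13}. With an i.i.d.\ matrix it is still possible \cite{WV12}, but under Hypothesis \ref{hyp} it takes exponential time.

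\vspace{0.2cm}

\noindent{\bf Example 2 (The factor $2\log(n/k)$).} Consider priors with $\prob(X\ne0)\le\epsilon$. By scaling, the supremum of $\tilde\delta(p_X)$ over this class is the largest Bayes risk in unit Gaussian noise. This equals $(2+o(1))\,\epsilon\log(1/\epsilon)$ as $\epsilon\to0$ \cite{DJ94}. Thus the familiar count $2k\log(n/k)$ of $\ell_1$ minimization, although unnecessary in the information-theoretic sense, is necessary to leading order for efficient stable recovery from i.i.d.\ Gaussian measurements, under Hypothesis \ref{hyp}.

\vspace{0.2cm}

\noindent{\bf Example 3 (Noisy phase retrieval).} Let $p_X=\normal(0,\rho)$ with $\rho+\sigma^2=1$, and let the channel be even. Equation (\ref{eq:expansion}) below shows that $\psi_*=\rho$ whenever
\[
\delta\,\rho^2\,\E\big\{(\E[\zeta^2|Y]-1)^2\big\}<1\,.
\]
Under Hypothesis \ref{hyp}, no subexponential algorithm then achieves positive correlation with $x$. This is exactly the threshold of the spectral method of Mondelli and Montanari \cite{MM19}.

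\vspace{0.2cm}

Why should one believe Hypothesis \ref{hyp}? The generative exponent $k$ was introduced by Damian et al.\ \cite{DPLB24}, who prove statistical query and low-degree lower bounds of order $d^{k/2}$ on the sample size. The problem is a labeled form of non-Gaussian component analysis \cite{DKS17}. At linear sample size, their low-degree expansion stays bounded up to degree proportional to $d$. Indeed, its $j$-th term is $\E\<\theta,\theta'\>^j\le(j/d)^{j/2}$ times the coefficient of $z^j$ in $(1+\sum_{k\ge3}\lambda_k^2z^k)^{\alpha d}$, where $\lambda_k\le1$. Evaluating at $z=(j/\alpha d)^{1/3}$ bounds this term by $(e^2\alpha^{1/3}(j/d)^{1/6})^j$. This is the usual evidence for exponential hardness.

The results have the following limitations.
\begin{itemize}
\item Theorem \ref{thm:CS} and Corollary \ref{coro} are conditional. We do not prove Hypothesis \ref{hyp}, nor derive it from a worst-case assumption.
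\item The reduction takes time $e^{o(n)}$. It derives exponential hardness from exponential hardness. It does not show that polynomial-time hardness of single-index models would suffice for a polynomial-time conclusion.
\item We need $\sigma>0$. Some such condition is unavoidable, since lattice reduction recovers discrete signals from very few noiseless measurements \cite{GZ18}.
\item For nonlinear channels the prior must contain a Gaussian component, which may be arbitrarily small.
\end{itemize}

\subsection{How does the reduction work?}

Run AMP until it has nearly converged, and condition on all the matrix--vector products it has computed. Up to a factor $e^{o(n)}$, the posterior of $(x,\zeta)$ is then a product measure. Let $U=(u,p)$ be the deviation of $(x,\zeta)$ from the mean of this measure. The unexplored part of $A$ is a Gaussian matrix conditioned on $Au+\sigma w=p$. To improve on AMP, an algorithm must find a vector correlated with $u$.

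The coordinates of $U$ are independent and centered, with known laws. After standardization, they can therefore be realized as the projections $\<a_i,\theta\>$ in a single-index model of generative exponent at least three. The label $\ell_i$ names the law of $U_i$. The task is then to generate $A$ from the samples $a_i$, without knowing $U$.

We first do so when $U$ is Gaussian. In that case the posterior of $U$ given $A$ is nearly Gaussian, and it is well conditioned because the slope of $\T$ at the AMP fixed point is below one. \emph{This is where the sharp threshold comes from.} A draw from such a posterior can be produced in two stages: pick a random subspace of small linear dimension, then a random point near it. We sample $A$ together with such a subspace, and rotate the subspace onto the column space of the sample matrix.

Finally, the construction commutes with rotations inside groups of coordinates of equal variance. Its correctness therefore depends on $U$ only through finitely many norms, and so carries over to non-Gaussian $U$.

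\subsection{Further related work}

The Bayes error for these models was determined in \cite{RP19,BKM19}. Lower bounds in terms of the AMP error are known for convex penalties \cite{CM22} and for first-order methods \cite{CMW20,MWu24}. For rank-one matrix estimation, Montanari and Wein \cite{MW22} proved that polynomials of constant degree cannot improve on AMP. Li \cite{Li26} extended this to polynomially growing degree, and Fu, Jones, Sohn and Wein \cite{FJSW26} to degree $o(n)$. These results are unconditional, but each concerns a restricted class of estimators.

Reductions apply to all algorithms, but usually locate thresholds only up to constant or logarithmic factors. Wein \cite[Section 7.1]{Wei25} raises the problem of obtaining sharp thresholds in this way. For isotropic Gaussian designs, Gupte, Vafa and Vaikuntanathan \cite{GVV24} derive hardness of sparse regression from lattice problems in a regime where the signal is not identifiable. Lou, Bresler and Pananjady \cite{LBP25} give reductions establishing the gap between $k$ and $k^2$ samples in sparse phase retrieval. We know of no earlier reduction that identifies the optimal error, or the measurement threshold, in model (\ref{eq:linear}).

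Several ingredients come from earlier work. Conditioning on AMP iterates is due to Bolthausen \cite{Bol14}, see also \cite{BM11}. Models with a planted AMP fixed point were used for spin glasses in \cite{HMP24}. Lemma \ref{lem:Gordon} is a relative of the local convexity of the TAP free energy, established through Gordon's inequality in \cite{CFLM23}. Random rotations appear in the reductions of \cite{BB19}, and rotating a subspace to plant a vector quietly is an idea of \cite{BKW20}.

\section{Construction of the reduction}\label{sec:Construction}

\subsection{Conventions}

The letters $Z$ and $G$ denote independent standard Gaussian variables and matrices, and $\varphi_v$ is the centered Gaussian density with covariance $vI$. Constants $c,C>0$ do not depend on $n$. Asymptotic statements may be read along any subsequence.

A sequence of probabilities, or of expectations of $[0,1]$-valued functions, is \emph{appreciable} if it is at least $e^{-o(n)}$. Random variables $\xi_n$ \emph{tend to zero exponentially} if $\prob(|\xi_n|>\ve)\le e^{-c(\ve)n}$ for each $\ve>0$ and large $n$. In that case an appreciable event stays appreciable after intersection with $\{|\xi_n|\le\ve_n\}$, provided $\ve_n\to0$ slowly enough. We use this repeatedly.

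Our algorithms are described in exact arithmetic. They consist of linear algebra, Gaussian sampling and calls to a given circuit, and any number that does not depend on the input can be hard-wired. If a circuit reads $b$ digits, we compute its input to $b+n$ digits, at cost polynomial in $b$ and $n$. The digits it reads are then correct unless a Gaussian input lies within $2^{-b-n}$ of a multiple of $2^{-b}$. This event is exponentially unlikely, and we count it from the outset as a failure of that circuit. Labels in a compact metric space are encoded so that their leading digits identify their cells in a refining sequence of finite partitions.

\subsection{The planted matrix}

Let $N=n+m$. We call the first $n$ coordinates of $\reals^N$ \emph{inputs} and the others \emph{outputs}. For $U=(u,p)\in\reals^n\times\reals^m$, let $\K_U$ be the law of a matrix $A$ with i.i.d.\ $\normal(0,1/n)$ entries, conditioned on $Au+\sigma w=p$. Explicitly,
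\begin{equation}\label{eq:K}
A=\frac{p\,u^{\sf T}}{nV_u}+\frac{G\,C_u}{\sqrt n}\,,\qquad V_u=\sigma^2+\frac{\|u\|^2}{n}\,,\qquad C_u=\Big(I-\frac{uu^{\sf T}}{nV_u}\Big)^{1/2}.
\end{equation}
Its density with respect to the unconditioned law is $\varphi_{\sigma^2}(p-Au)/\varphi_{V_u}(p)$. We write $\K_U(f)=\int f\,\de\K_U$.

\begin{lemma}\label{lem:cont}
If $\|U\|=O(\sqrt n)$ and $\|U-U'\|=o(\sqrt n)$, then $\K_U(f)^2\le e^{o(n)}\K_{U'}(f)$ for all $f$ with values in $[0,1]$. The same inequality holds for two Gaussian laws with a common covariance $\succeq cI$, whose means are at distance $o(\sqrt n)$.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, it suffices that the likelihood ratio have second moment $e^{o(n)}$. This is immediate in the second case. In the first, the rows of $\sqrt n A$ are independent Gaussians with covariances between $cI$ and $I$. Passing from $U$ to $U'$ changes the covariance by $o(1)$ in Frobenius norm, and changes the means by vectors of total squared norm $o(n)$. Each row contributes to the logarithm of the second moment at most $C$ times the sum of the squares of these two changes.
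\end{proof}

\subsection{From samples to a sensing matrix}\label{sec:Map}

A \emph{block structure} is a partition of $[N]$ into a fixed number of sets $I_l$, each containing only inputs or only outputs, together with fixed variances $v_l>0$. We require $N_l/n\to\alpha_l>0$, where $N_l=|I_l|$. A subscript $l$ on a vector or matrix selects the rows in $I_l$. Let $D$ be the diagonal matrix equal to $v_l$ on $I_l$, and set
\begin{equation}\label{eq:block}
\begin{gathered}
V=\sigma^2+\sum_{\sIn}\alpha_lv_l\,,\qquad \Gamma(v)=\frac1V-\frac v{V^2}\,,\qquad s=\sum_{\sOut}\alpha_l\Gamma(v_l)\,,\\
\kappa_1=\sum_{\sIn}\alpha_lv_l^2\,,\qquad\kappa_2=\sum_{\sOut}\alpha_l\Gamma(v_l)^2\,.
\end{gathered}
\end{equation}
The structure is \emph{stable} if $\kappa_1\kappa_2<1$. For a matrix $A$, let $H(A)$ be the symmetric matrix of the quadratic form
\begin{equation}\label{eq:Q}
\cQ(U)=U^{\sf T}D^{-1}U-s\|u\|^2-\frac{\|p\|^2}{V}+\frac{\|p-Au\|^2}{\sigma^2}\,.
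\end{equation}
A \emph{block rotation} is an orthogonal matrix $O=\oplus_lO_l=O_{\sIn}\oplus O_{\sOut}$. It acts on matrices by $O\cdot A=O_{\sOut}AO_{\sIn}^{\sf T}$.

The reduction has a parameter $\tau\in(0,1)$. It receives $B\in\reals^{N\times d}$, with $2d\le\min_lN_l$, and proceeds as follows.
\begin{enumerate}
\item Draw $U'\sim\normal(0,D)$ and $A'\sim\K_{U'}$. Let $\Sigma=D^{-1/2}H(A')^{-1}D^{-1/2}$.
\item With independent standard Gaussian $N\times d$ matrices $G^0,G^1,G^2$, let
\[
B'=\sqrt{1-\tau^2}\,B+\tau G^0\,,\qquad E=(\Sigma-2\tau^2I)^{1/2}G^1\,.
\]
\item For each block, let $\Pi_l$ be the projector onto the column space of $E_l$. Let $F_l$ be a uniformly random orthonormal $d$-frame in the range of $\Pi_l^\perp$, and put
\[
E_l'=E_l+\tau\Pi_lG^2_l\,,\qquad\Delta_l=(1-\tau^2)B_l'^{\sf T}B'_l-E_l'^{\sf T}E_l'\,.
\]
\item Choose $O_l$ uniformly among the orthogonal matrices that satisfy
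\begin{equation}\label{eq:rot}
\sqrt{1-\tau^2}\;O_lB_l'=E_l'+F_l\Delta_l^{1/2}\,.
\end{equation}
Such matrices exist, because $\sqrt{1-\tau^2}B_l'$ and the right-hand side have the same Gram matrix.
\item Output $O^{-1}\cdot A'$. If an inverse or a square root was undefined, output $0$.
\end{enumerate}
We denote by $\R_U$ the law of the output when
\begin{equation}\label{eq:B}
B=D^{-1/2}U\,\theta^{\sf T}+G(I-\theta\theta^{\sf T})\,,\qquad\theta\mbox{ uniform on the unit sphere of }\reals^d.
\end{equation}

\subsection{The augmented model and the residual problem}\label{sec:Aug}

Starting from a smooth model, we give the algorithm a little extra information. Fix $\Lambda>0$ and $\delta'>\delta$.
\begin{itemize}
\item Increase the undersampling rate to $\delta'$.
\item For each entry $X=X_0+\beta Z$ of the signal, reveal $S=X_0{\bf 1}\{|X_0|>\Lambda\}$.
\item Write the channel input as $\xi=\zeta+\sigma'w'$, where now $\zeta=Ax+\sigma'w$ and $\sigma'=\sigma/\sqrt2$. Append $\xi_a{\bf 1}\{|\xi_a|>\Lambda\}$ to $y_a$.
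\end{itemize}
This is the \emph{augmented model}. When discussing it we drop the primes from $\delta'$ and $\sigma'$, and $\mmse$ is computed conditionally on $S$. An algorithm for the original model applies to it, by ignoring the extra data.

It is convenient to realize all the scalar channels on one probability space. With independent standard Brownian motions $W,W'$, put
\[
Z(s)=sX+W(s)\,,\qquad\Omega(\psi)=W'(\rho-\psi)\,,\qquad\zeta=W'(\rho+\sigma^2)\,,
\]
and generate $Y$ from $\zeta$. Let $\nu_{\sIn}(s)$ be the conditional law of $X$ given $(S,Z(s))$, shifted to have mean zero. Define $\nu_{\sOut}(\psi)$ likewise from the law of $\zeta$ given $(Y,\Omega(\psi))$. These are random probability measures, with variances $v_{\sIn}(s)$ and $v_{\sOut}(\psi)$. With $V=\sigma^2+\psi$ and $\Gamma$ as in (\ref{eq:block}), Appendix \ref{app:Aug} shows that, with or without augmentation,
\begin{equation}\label{eq:der}
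\mmse'(s)=-\E\,v_{\sIn}^2\,,\qquad J(\psi)=\E\,\Gamma(v_{\sOut})\,,\qquad J'(\psi)=-\E\,\Gamma(v_{\sOut})^2\,.
\end{equation}

Set $\psi_0=\mmse(0)$, $s_t=\delta J(\psi_t)$ and $\psi_{t+1}=\mmse(s_t)$, and call the limits $\psi_\infty,s_\infty$. Let $\mu_{\sIn}$ and $\mu_{\sOut}$ be the distributions of $\nu_{\sIn}(s_\infty)$ and $\nu_{\sOut}(\psi_\infty)$.

\begin{definition}
In the \emph{residual problem}, laws $\nu_1,\dots,\nu_N$ are drawn independently, from $\mu_{\sIn}$ for inputs and from $\mu_{\sOut}$ for outputs. Then $U=(u,p)$ is drawn from $\otimes_i\nu_i$, and $A$ from $\K_U$. The algorithm receives $A$ and $\nu_1,\dots,\nu_N$.
\end{definition}

For $R\ge1$, let $\cC_R$ be the set of laws of $U_0+bZ$, where $\E U_0=0$, $|U_0|\le R$ and $1/R\le b\le R$. This set is compact in the Wasserstein distance $W_2$, and its members are uniformly sub-Gaussian.

\section{Key lemmas and proof of the main theorems}\label{sec:Lemmas}

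The first lemma disposes of degenerate fixed points.

\begin{lemma}\label{lem:aug}
For a smooth model and $\ve>0$, one can choose $\Lambda$ and $\delta'$ so that the augmented model has the following properties.

$(a)$ The sequence $\psi_t$ decreases strictly, and $\psi_\infty\ge\psi_*-\ve$, where $\psi_*$ refers to the original model. The sequence $s_t$ is positive and increases strictly.

$(b)$ For some $R$, all the laws $\nu_{\sIn}(s_t)$ and $\nu_{\sOut}(\psi_t)$, $0\le t\le\infty$, belong to $\cC_R$.

$(c)$ At the fixed point, $\T'(\psi_\infty)=\delta\,\E\{v_{\sIn}^2\}\,\E\{\Gamma(v_{\sOut})^2\}<1$.
\end{lemma}

The next two lemmas concern such an augmented model. They show that improving on AMP means solving the residual problem, and that the hidden vector of this problem can be produced by a single-index model.

\begin{lemma}\label{lem:cond}
Suppose that a subexponential algorithm achieves $\|\hx-x\|^2\le n(\psi_\infty-\ve)$ with probability bounded away from zero. Then there are $c>0$ and a subexponential algorithm for the residual problem whose output satisfies $\|\hu\|\le1$, and $\<\hu,u\>\ge c\sqrt n$ with appreciable probability.
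\end{lemma}

\begin{lemma}\label{lem:source}
There is a noisy single-index model of generative exponent at least three whose label is either a blank or a triple $(j,\nu,v)$. Here $j\in\{\sIn,\sOut\}$, both values having positive probability, $\nu\in\cC_R$, and $v>0$ takes finitely many values. Further:

$(a)$ Given $j$, we have $\nu\sim\mu_j$. Given $(j,\nu)$, we have $\sqrt v\,\<a,\theta\>\sim\nu$.

$(b)$ Consider blocks indexed by the pairs $(j,v)$ of positive probability, with variance $v$ and sizes $\alpha_{(\sIn,v)}=\prob(v|\sIn)$, $\alpha_{(\sOut,v)}=\delta\,\prob(v|\sOut)$. This block structure is stable.
\end{lemma}

The following lemma is the center of the argument. It applies to deterministic vectors $U$, however structured.

\begin{lemma}\label{lem:plant}
For a stable block structure there are $\tau,\gamma>0$, depending only on $\sigma$ and $(\alpha_l,v_l)$, such that the following holds with $d=\lfloor\gamma n\rfloor$. Let $U$ be any sequence of vectors with $\|U_l\|^2=N_lv_l+o(n)$ for all $l$, and let $f$ be any sequence of functions with values in $[0,1]$. If $\K_U(f)$ is appreciable, so is $\R_U(f)$.
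\end{lemma}

The last lemma amplifies the probability of success.

\begin{lemma}\label{lem:amp}
In a noisy single-index model, suppose that a subexponential algorithm uses $O(d)$ samples and outputs a unit vector with $\<\htheta,\theta\>\ge c$ with appreciable probability. Then, for some $c'>0$, another such algorithm achieves $|\<\htheta,\theta\>|\ge c'$ with probability tending to one.
\end{lemma}

\begin{proof}[Proof (Theorem \ref{thm:Equiv})]
Suppose that AMP is not optimal for some smooth model. Normalize the output of the offending algorithm, and fix its scalar multiplier from a fine finite grid. For some $\ve>0$, we obtain $\|\hx-x\|^2\le n(\psi_*-2\ve)$ with probability bounded away from zero, along a subsequence. Lemmas \ref{lem:aug} and \ref{lem:cond} give an algorithm $\hu$ for the residual problem.

Take $Cn$ samples from the model of Lemma \ref{lem:source}, in the dimension $d=\lfloor\gamma n\rfloor$ given by Lemma \ref{lem:plant}. Keep the first $n$ samples with $j=\sIn$ and the first $m$ with $j=\sOut$. For $C$ large, there are enough of them except with exponentially small probability. Let $B$ have the retained vectors $a_i$ as rows, group the indices according to $(j_i,v_i)$, and put $U=D^{1/2}B\theta$.

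By Lemma \ref{lem:source}$(a)$, the pair $((\nu_i),U)$ is distributed as in the residual problem. Given the labels and $U$, the matrix $B$ has the law (\ref{eq:B}). Since $\E[\<a,\theta\>^2|\ell]=1$, the quantities $N_l/n-\alpha_l$ and $(\|U_l\|^2-N_lv_l)/n$ tend to zero exponentially.

Let $f(A)$ be the probability that $\<\hu,u\>\ge c\sqrt n$, given $A$, the labels and $U$. We know that $\E\,\K_U(f)$ is appreciable. Hence there is an appreciable set of labels and vectors $U$ on which the assumptions of Lemma \ref{lem:plant} hold uniformly. The infimum of $\R_U(f)$ over this set is appreciable, as we see by applying the lemma to a sequence of near-minimizers.

We can therefore run $\hu$ on the output of the reduction, and obtain $\<\hu,u\>\ge c\sqrt n$ with appreciable probability. Put $b=B^{\sf T}D^{1/2}(\hu,0)$. Then $\<b,\theta\>=\<\hu,u\>$. Also $\|b\|\le C\sqrt n$ except with exponentially small probability, because $B$ is a submatrix of a standard Gaussian matrix with $O(n)$ rows and columns. Thus $b/\|b\|$ satisfies the assumption of Lemma \ref{lem:amp}, and Hypothesis \ref{hyp} fails.

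For the converse, consider a model with $p_X=\normal(0,\rho)$, $\rho+\sigma^2=1$ and $\E[\zeta|Y]=0$. Then $J(\rho)=0$ and $\mmse(s)=\rho/(1+\rho s)$. As $q\downarrow0$, we have $v_{\sOut}(\rho-q)\to\Var(\zeta|Y)$ in $L^2$ (Appendix \ref{app:Aug}). By (\ref{eq:der}),
\begin{equation}\label{eq:expansion}
\T(\rho-q)=\rho-q\,\delta\rho^2\,\E\big\{(\E[\zeta^2|Y]-1)^2\big\}+o(q)\,.
\end{equation}
Now suppose that Hypothesis \ref{hyp} fails for $(r,P)$ and $\alpha$. Take the smooth model with channel $P$, $p_X=\normal(0,r^2)$, $\sigma^2=1-r^2$, $\delta=\alpha$ and $n=d$. By (\ref{eq:expansion}), $\psi_*=\rho$.

For fixed $\eta>0$, the event $|\,\|x\|-r\sqrt n\,|\le\eta$ has probability bounded away from zero, and is independent of $\theta=x/\|x\|$. Given such an $x$, the Kullback--Leibler divergence between $(\sqrt nA,y)$ and the single-index data is at most $\alpha\eta^2/(2\sigma^2)$. Choose $\eta$ small. By Pinsker's inequality, the single-index algorithm has a constant correlation with $x$, with probability bounded away from zero along a subsequence. So AMP is not optimal for this model.
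\end{proof}

\begin{proof}[Proof (Theorem \ref{thm:CS})]
Let $C=(2+\sqrt\delta)^2$, so that $AA^{\sf T}\prec CI$ with probability tending to one. For small $\beta$, consider the smooth linear model with signal $\tilde x=x+\beta g$, $g\sim\normal(0,I_n)$, and noise variance $\sigma^2-C\beta^2$. Add to its observations a Gaussian vector with covariance $\beta^2(CI-AA^{\sf T})$. Given $(A,x)$, the result has law $\normal(Ax,\sigma^2I)$.

An algorithm with error at most $\psi_*-\ve$ in the original model thus has error at most $\psi_*-\ve+O(\beta)$ in the smooth one. Choose $\psi>\psi_*-\ve/2$ with $\T(\psi)>\psi$. The smoothed prior has minimum mean square error
\[
\frac{\beta^2}{1+s\beta^2}+\frac1{(1+s\beta^2)^2}\,\mmse\Big(\frac s{1+s\beta^2}\Big)\,,
\]
so the inequality $\T(\psi)>\psi$ persists in the smooth model when $\beta$ is small. This contradicts Theorem \ref{thm:Equiv}.
\end{proof}

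\begin{proof}[Proof (Corollary \ref{coro})]
Choose $s$ with $s\cdot\mmse(s)>\delta$ and let $\psi=\delta/s$. For every $\sigma$ we have $\T(\psi)\ge\mmse(s)>\psi$. Hence $\psi_*\ge\delta/s$, and Theorem \ref{thm:CS} applies.
\end{proof}

\section{Conditioning on the AMP iterates: Proof of Lemma \ref{lem:cond}}\label{sec:Cond}

\subsection{State evolution}

Put $V_t=\sigma^2+\psi_t$ and define
\[
\eta_t(z,S)=\E[X\,|\,S,Z(s_t)=z]\,,\qquad g_t(\omega,Y)=V_t^{-1}\,\E[\zeta-\omega\,|\,Y,\Omega(\psi_t)=\omega]\,.
\]
Bayes AMP starts from $x_i^0=\E[X|S=S_i]$ and $g^{-1}=0$, and iterates
\begin{equation}\label{eq:AMP}
\omega^t=Ax^t-\psi_tg^{t-1},\quad g^t=g_t(\omega^t,y),\quad z^t=A^{\sf T}g^t+s_tx^t,\quad x^{t+1}=\eta_t(z^t,S)\,.
\end{equation}
We need the joint form of state evolution \cite{JM13,CMW20,MWu24}. Appendix \ref{app:SE} explains how the following statement is obtained from the standard one.

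\begin{propo}\label{prop:SE}
Fix $t$. Empirical averages of functions of $(x_i,S_i,z_i^0,\dots,z_i^t)$ converge in probability to expectations under the law of $(X,S,Z(s_0),\dots,Z(s_t))$. The same holds for $(\zeta_a,y_a,\omega_a^0,\dots,\omega_a^t)$ and $(\zeta,Y,\Omega(\psi_0),\dots,\Omega(\psi_t))$. The functions must be measurable, continuous in the iterates, and of at most quadratic growth in $(x,S,z)$ or in $(\zeta,\xi,\omega)$.
\end{propo}

In the limit, both $(x^k)$ and $(g^k)$ have orthogonal increments. More precisely, for $k\le l$,
\begin{equation}\label{eq:gram}
\<x^k,x^l\>/n\to\rho-\psi_k\,,\qquad\<g^k,g^l\>/n\to s_k\,,
\end{equation}
see again Appendix \ref{app:SE}. By Lemma \ref{lem:aug}$(a)$, the two limiting Gram matrices are nonsingular. (If $\psi_0=\rho$, then $x^0=0$ and we omit it.)

\subsection{The posterior is dominated by a product measure}

Fix $t$. Let the \emph{history} $\cH$ consist of $S$, $y$, and the products $Ax^k$, $A^{\sf T}g^k$ for $k\le t$. Let $P_1$ and $P_2$ project onto the spans of $x^0,\dots,x^t$ and of $g^0,\dots,g^t$. The matrix $A_0=A-P_2^\perp AP_1^\perp$ is a function of $\cH$, and $\|A_0\|\le C$ with probability tending to one, where $C$ does not depend on $t$.

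Given $(S,y)$, the law of $(x,\zeta,A)$ has density proportional to $\varphi_{\sigma^2}(\zeta-Ax)$ with respect to the product of the Gaussian law of $A$ and the measure
\[
\pi(\de x,\de\zeta)=\prod_ip(\de x_i|S_i)\prod_ap(y_a|\zeta_a)\,\de\zeta_a\,.
\]
The likelihood $p(y_a|\zeta_a)$ exists because the augmented channel begins by adding Gaussian noise. Each vector multiplied by $A$ or $A^{\sf T}$ in (\ref{eq:AMP}) is a function of $(S,y)$ and of the earlier products. Under the Gaussian law, therefore, $P_2^\perp AP_1^\perp$ remains a projected Gaussian matrix given $\cH$.

Put $U'=(u',p')$, where $u'=P_1^\perp x$ and $p'=P_2^\perp(\zeta-A_0x)$. Integrating out the unexplored part of $A$ shows that the posterior of $(x,\zeta)$ given $\cH$ has $\pi$-density proportional to
\begin{equation}\label{eq:post}
\varphi_{\sigma^2}\big(P_2(\zeta-A_0x)\big)\;\varphi_{V_{u'}}(p')\,.
\end{equation}
The two Gaussian densities are taken on the ranges of $P_2$ and $P_2^\perp$. The same computation shows that, given $(\cH,x,\zeta)$,
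\begin{equation}\label{eq:resA}
A\stackrel{\rm d}{=}A_0+P_2^\perp\tilde AP_1^\perp\,,\qquad\tilde A\sim\K_{U'}\,.
\end{equation}

Let $Q$ be the product probability measure whose $\pi$-density is proportional to
\begin{equation}\label{eq:tilt}
\exp\Big\{\<z^t,x\>-\frac{s_t}2\|x\|^2-\frac{\|\zeta-\omega^t\|^2}{2V_t}\Big\}\,.
\end{equation}
Its factors are the scalar posteriors, and its mean is $(\bar x,\bar\zeta)=(x^{t+1},\omega^t+V_tg^t)$. We change variables to $U=(u,p)=(x-\bar x,\zeta-\bar\zeta)$, so that $Q$ becomes a product of laws in $\cC_R$.

Let $\cT$ be the set of $U$ for which, up to errors bounded by a fixed sequence $o(n)$,
\[
\|u\|^2=n\psi_{t+1},\quad\|p\|^2=m\,\E v_{\sOut}(\psi_t),\quad\<u,\bar x\>=\<u,x^k\>=\<u,z^k\>=\<p,\omega^k\>=\<p,g^k\>=0\quad(k\le t).
\]
By the Markov property of Brownian motion, conditioning on the earlier values $Z(s_k)$ or $\Omega(\psi_k)$ does not change the scalar posteriors. Proposition \ref{prop:SE} therefore shows that the true $U$ lies in $\cT$ with probability tending to one, if the error sequence is large enough. Together with Chebyshev's inequality, it also gives $Q(\cT)\ge1/2$, with probability tending to one over $\cH$.

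Let $e=\bar\zeta-A_0\bar x$. By (\ref{eq:AMP}) and (\ref{eq:gram}), $e$ is a combination of the vectors $\omega^k,g^k$ with bounded coefficients. For the same reasons, $\|P_1u\|$, $\|P_2p\|$ and $\|A_0u\|$ are $o(\sqrt n)$ on $\cT$. For the last of these, write $A_0u=P_2Au+P_2^\perp AP_1u$ and use $A^{\sf T}g^k=z^k-s_kx^k$. Hence on $\cT$, up to vectors of norm $o(\sqrt n)$,
\begin{equation}\label{eq:Uprime}
u'=u+P_1^\perp\bar x\,,\qquad p'=p+P_2^\perp e\,,\qquad P_2(\zeta-A_0x)=P_2e\,.
\end{equation}
Moreover $\<u,P_1^\perp\bar x\>$ and $\<p,P_2^\perp e\>$ are $o(n)$. It follows that both (\ref{eq:post}) and (\ref{eq:tilt}) are constant on $\cT$ up to factors $e^{o(n)}$. So is the density of the posterior with respect to $Q$. This density integrates to one and $Q(\cT)\ge1/2$, whence
\begin{equation}\label{eq:dom}
\prob(\de U\,|\,\cH)\le e^{o(n)}\,Q(\de U)\qquad\mbox{on }\cT.
\end{equation}

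Finally, $e=V_tg^t-\psi_tg^{t-1}-A_0(x^{t+1}-x^t)$ by (\ref{eq:AMP}). Therefore $\|P_1^\perp\bar x\|+\|P_2^\perp e\|\le C\|x^{t+1}-x^t\|$. By (\ref{eq:gram}) and (\ref{eq:Uprime}),
\begin{equation}\label{eq:hint}
\|U'-U\|^2\le Cn(\psi_t-\psi_{t+1})+o(n)\qquad\mbox{on }\cT.
\end{equation}

\subsection{Passing to the fixed point}

Let $t=t(n)\to\infty$ so slowly that the estimates above still hold with probability tending to one. The right-hand side of (\ref{eq:hint}) is now $o(n)$. The scalar posteriors depend continuously on their parameters. By Proposition \ref{prop:SE}, we may thus also assume that the empirical distributions of the input and output factors of $Q$ converge to $\mu_{\sIn}$ and $\mu_{\sOut}$.

By averaging, fix for each $n$ a history with all these properties, for which the event
\[
U\in\cT\,,\qquad\|\hx-x\|^2\le n(\psi_\infty-\ve)
\]
has conditional probability bounded away from zero. Hard-wire this history. On input $\tilde A$, run the given algorithm on the matrix in (\ref{eq:resA}), put $b=\hx-\bar x$, and output $\hu=b/\|b\|$ (or $0$ if $b=0$). On the displayed event, $\|u-b\|^2\le\|u\|^2-\ve n/2$. Hence
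\[
2\<b,u\>\ge\|b\|^2+\ve n/2\ge\|b\|\sqrt{2\ve n}\,.
\]
By (\ref{eq:dom}), (\ref{eq:hint}) and Lemma \ref{lem:cont}, the event $\<\hu,u\>\ge\sqrt{\ve n/2}$ is appreciable when $U\sim Q$ and $\tilde A\sim\K_U$.

It remains to replace the factors of $Q$ by the random laws $\nu_i$ of the residual problem. Take refining finite partitions of $\cC_R$ whose diameters tend to zero, and whose cell boundaries are null for $\mu_{\sIn}+\mu_{\sOut}$. Use a partition whose level grows slowly with $n$. With probability tending to one, the two lists of laws have the same cell counts on each side, up to a total discrepancy $o(n)$.

The algorithm permutes the inputs, and the outputs, so as to match cells. This is legitimate because $\K_U$ is equivariant under such permutations. After matching, we can couple $U\sim Q$ and $U''\sim\otimes_i\nu_i$, independently across coordinates, with $\E\|U-U''\|^2=o(n)$. By Bernstein's inequality, $\|U-U''\|^2/n$ tends to zero exponentially. A second application of Lemma \ref{lem:cont} proves Lemma \ref{lem:cond}, with $c=\sqrt\ve/2$. \qed

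\section{Analysis of the reduction: Proof of Lemma \ref{lem:plant}}\label{sec:Plant}

\subsection{Outline}

We call the law $U\sim\normal(0,D)$, $A\sim\K_U$ the \emph{Gaussian model}. The proof has four steps.
\begin{enumerate}
\item[$(i)$] In the Gaussian model, stability makes $H(A)$ well conditioned.
\item[$(ii)$] The posterior of $U$ is then dominated by $\normal(0,H(A)^{-1})$.
\item[$(iii)$] When $U$ is Gaussian, the reduction reproduces this posterior.
\item[$(iv)$] Symmetry transfers the conclusion to every $U$ with the right block norms.
\end{enumerate}

\subsection{Stability implies good conditioning}

\begin{lemma}\label{lem:Gordon}
In the Gaussian model, $cI\preceq H(A)\preceq CI$ except with exponentially small probability.
\end{lemma}
\begin{proof}
The upper bound holds because $\|A\|\le C$, by (\ref{eq:K}). For the lower bound we use Gordon's inequality \cite{Gor85,TOH15} in the following form. Let $\iota$ range over a compact set, and let $z_\iota\in\reals^n$, $k_\iota\in\reals^m$, $c_\iota\in\reals$ be continuous in $\iota$. Let $h\in\reals^n$ and $g\in\reals^m$ have i.i.d.\ $\normal(0,1/n)$ entries. Then
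\[
\prob\Big\{\exists\iota:\ \big\|k_\iota-Gz_\iota/\sqrt n\big\|\le c_\iota\Big\}\le2\,\prob\Big\{\exists\iota:\ \big\|k_\iota-\|z_\iota\|g\big\|-\<h,z_\iota\>\le c_\iota\Big\}.
\]

Fix a small $\ve>0$, and condition on a vector $U$ whose squared block norms are within $\ve n$ of $N_lv_l$. Put $\bar u=u/\sqrt n$ and $\bar p=p/\sqrt n$. For a unit vector $(z,q)\in\reals^n\times\reals^m$, define
\[
a=\<\bar u,z\>\,,\qquad\lambda=\|C_uz\|\,,\qquad f=a\bar p/V_u+\lambda g\,,\qquad e=q-f\,,\qquad b=\|e\|/V\,.
\]
Note that $\lambda^2=\|z\|^2-a^2/V_u$. Let $\cQ_0$ be the form (\ref{eq:Q}) without its last term. We must show that $\|q-Az\|>\sigma(c-\cQ_0(z,q))^{1/2}$ on the set of unit vectors where $\cQ_0\le c$. By (\ref{eq:K}) and Gordon's inequality, it suffices to prove that, except with exponentially small probability,
\[
\tilde\cQ\equiv\cQ_0(z,q)+\sigma^{-2}\big(\|e\|-\<h,C_uz\>\big)_+^2\ge2c\qquad\mbox{for all unit vectors }(z,q).
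\]

We may assume that the blockwise inner products among $h,\bar u$ and among $g,\bar p$ are within $\ve$ of their conditional expectations. In the rest of this proof, relations hold up to errors $O(\ve)$, uniformly in $(z,q)$. We also write $D$ for its restrictions to inputs and to outputs, and $\Gamma=\Gamma(D)$ on the outputs.

We have $\<h,C_uz\>=\<h,z\>$, and $\sigma^{-2}(t)_+^2\ge2bt-\sigma^2b^2$ for every real $t$. Complete the squares by setting
\[
z'=z-bDh\,,\qquad q'=q-Df/V\,.
\]
Since $h^{\sf T}Dh=V-\sigma^2$, we obtain
\begin{align*}
\tilde\cQ&\ge z'^{\sf T}D^{-1}z'-s\|z\|^2+q^{\sf T}D^{-1}q+\frac{\|e\|^2-\|q\|^2}{V}\\
&=z'^{\sf T}D^{-1}z'+q'^{\sf T}D^{-1}q'+f^{\sf T}\Gamma f-s\|z\|^2\,.
\end{align*}
Now $g^{\sf T}\Gamma g=s$ and $g^{\sf T}\Gamma\bar p=0$. Also $\bar p^{\sf T}\Gamma\bar p/V^2=s/V-\kappa_2$, because $v/V^2=1/V-\Gamma(v)$. Therefore
\[
f^{\sf T}\Gamma f=a^2(s/V-\kappa_2)+s\lambda^2=s\|z\|^2-\kappa_2a^2\,.
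\]
Further $a=\<\bar u,z'\>$ and $\bar u^{\sf T}D\bar u=\kappa_1$, so $a^2\le\kappa_1z'^{\sf T}D^{-1}z'$ by Cauchy--Schwarz. Hence
\begin{equation}\label{eq:coercive}
\tilde\cQ\ge(1-\kappa_1\kappa_2)\,z'^{\sf T}D^{-1}z'+q'^{\sf T}D^{-1}q'\,.
\end{equation}

It remains to check that $z'$ and $q'$ cannot both be small. From $e=q'-V\Gamma f$ and $\|\Gamma g\|^2=\kappa_2$ we get $b\le C(\|q'\|+\|z'\|)+\sqrt{\kappa_2}\,\|z\|$. Since $\|Dh\|^2=\kappa_1$,
\[
\|z\|\le\|z'\|+b\sqrt{\kappa_1}\le C(\|z'\|+\|q'\|)+\sqrt{\kappa_1\kappa_2}\,\|z\|\,.
\]
In addition, $\|q\|\le\|q'\|+C\|z\|$. As $\kappa_1\kappa_2<1$ and $(z,q)$ is a unit vector, $\|z'\|+\|q'\|$ is bounded below by a constant independent of $\ve$. The claim follows from (\ref{eq:coercive}) when $\ve$ is small.
\end{proof}

\subsection{The posterior in the Gaussian model}

Write $H=H(A)$ and $\Sigma=D^{-1/2}H^{-1}D^{-1/2}$, with diagonal blocks $\Sigma_{ll}$. Call $A$ \emph{good} if it satisfies the bounds of Lemma \ref{lem:Gordon} and $|\Tr\,\Sigma_{ll}-N_l|\le\ve_nn$ for all $l$. Here $\ve_n\to0$ sufficiently slowly.

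\begin{lemma}\label{lem:Gpost}
Suppose that $f(U,A)\in[0,1]$ has appreciable expectation in the Gaussian model. The expectation remains appreciable if we restrict to good $A$, and redraw $U$ from $\normal(0,H^{-1})$.
\end{lemma}
\begin{proof}
By the formula for the density of $\K_U$, the posterior density of $U$ is proportional to
\begin{equation}\label{eq:Gpost}
\exp\Big\{-\frac12U^{\sf T}HU+n\,\Phi\Big(\frac{\|u\|^2}n,\frac{\|p\|^2}n\Big)\Big\}\,,
\end{equation}
where
\[
2\Phi(a,b)=\frac b{\sigma^2+a}+\frac mn\log(\sigma^2+a)-sa-\frac bV\,.
\]
By the definitions of $V$ and $s$, the gradient of $\Phi$ tends to zero at the typical point $a=\sum_{\sIn}\alpha_lv_l$, $b=\sum_{\sOut}\alpha_lv_l$.

Let $U^{(l)}$ be $U$ with the coordinates outside $I_l$ set to zero. Integrate the vector field $H^{-1}U^{(l)}$ by parts against (\ref{eq:Gpost}). This is justified for almost every $A$, since the posterior has all moments and the gradient of its log-density grows polynomially. If $H\succeq cI$, we get
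\[
\big|v_l\Tr\,\Sigma_{ll}-N_lv_l\big|\le n\,\E[\Xi\,|\,A]\,,\qquad\Xi\equiv\frac1n\Big(\big|\|U_l\|^2-N_lv_l\big|+C\|\nabla\Phi\|\,\|U\|^2\Big)\,.
\]
The variable $\Xi$ depends only on $U\sim\normal(0,D)$. It tends to zero exponentially and has bounded second moment. Consequently
\[
\prob\big\{\E[\Xi|A]>2\ve\big\}\le\ve^{-1}\,\E\big\{\Xi\,{\bf 1}(\Xi>\ve)\big\}
\]
is exponentially small for each $\ve>0$.

We may thus restrict to good $A$, and to the set $\cT'$ of vectors whose squared block norms are within $\ve_n'n$ of $N_lv_l$. If $\ve_n'\to0$ slowly enough, $\cT'$ has mass at least $1/2$ under $\normal(0,H^{-1})$ for every good $A$. On $\cT'$ the term $n\Phi$ is constant up to $o(n)$. As in (\ref{eq:dom}), the posterior is therefore at most $e^{o(n)}\normal(0,H^{-1})$ on $\cT'$.
\end{proof}

\subsection{The reduction on Gaussian vectors}

For good matrices, $cI\preceq\Sigma\preceq CI$. Fix $\tau\in(0,1/2)$ with $2\tau^2<c$.

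\begin{lemma}\label{lem:Gred}
The following holds if $\gamma$ is small enough. Let $f(U,A)\in[0,1]$ satisfy $f(OU,O\cdot A)=f(U,A)$ for all block rotations $O$. If $f$ has appreciable expectation in the Gaussian model, it also has appreciable expectation when $U\sim\normal(0,D)$ and $A\sim\R_U$.
\end{lemma}
\begin{proof}
We use the notation of Section \ref{sec:Map}, and condition on a good matrix $A'$. By invariance, the value of $f$ on the output of the reduction is $f(OU,A')$. Put $\chi=D^{-1/2}U$. In view of Lemma \ref{lem:Gpost}, we must compare the law of $O\chi$ with $\normal(0,\Sigma)$.

Since $\chi$ is standard Gaussian, the matrices $B$ and $B'$ are standard Gaussian and independent of $\theta$. Moreover,
\begin{equation}\label{eq:chi}
\chi=B\theta=\sqrt{1-\tau^2}\,B'\theta+\tau g\,,
\end{equation}
where $g\sim\normal(0,I_N)$ is independent of $B'$, of $\theta$, and of everything else used to construct $O$ from $B'$.

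Standard bounds on Gaussian matrices show that, except with probability $Ce^{-d/2}$,
\[
\sigma_{\min}(B_l')\ge\sqrt{N_l}-2\sqrt d\,,\qquad\|E_l'\|\le\big(\Tr\,\Sigma_{ll}-2\tau^2N_l\big)^{1/2}+C\sqrt d\,.
\]
The leading term in the second bound is $((1-2\tau^2)N_l)^{1/2}$. For $\gamma$ small it follows that $\Delta_l\succeq cnI$, so the reduction does not fail. By (\ref{eq:rot}) and (\ref{eq:chi}),
\begin{equation}\label{eq:actual}
(O\chi)_l=E_l'\theta+F_l\Delta_l^{1/2}\theta+\tau g'_l\,,
\end{equation}
where $g'=Og$ is again standard Gaussian and independent of the other terms.

On the other hand, the vector $E\theta+\tau G^2\theta+\tau g'$ has law exactly $\normal(0,\Sigma)$. Its blocks are
\begin{equation}\label{eq:ideal}
E_l'\theta+\tau\Pi_l^\perp G_l^2\theta+\tau g_l'\,.
\end{equation}
Given $(\theta,B',E,E')$, the middle terms of (\ref{eq:actual}) and (\ref{eq:ideal}) are both rotationally invariant in the range of $\Pi_l^\perp$, independently across blocks. We couple them to point in the same direction. The squared norm of the second is $\tau^2(N_l-d)$, and that of the first is
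\[
(1-\tau^2)\|B'_l\theta\|^2-\|E_l'\theta\|^2=(1-\tau^2)N_l-(1-2\tau^2)N_l-\tau^2d=\tau^2(N_l-d)\,.
\]
These identities hold up to errors that, divided by $n$, tend to zero exponentially.

Thus (\ref{eq:actual}) and (\ref{eq:ideal}) are conditionally Gaussian with covariance $\tau^2I$, and we may assume that their centers are at distance $o(\sqrt n)$. Lemma \ref{lem:cont} completes the proof.
\end{proof}

\subsection{From Gaussian to deterministic vectors}

Both kernels are equivariant: if $A\sim\K_U$ then $O\cdot A\sim\K_{OU}$, and likewise for $\R$. For $\R$, note that rotating $U$ rotates $B'$ in law and leaves each $\Delta_l$ unchanged.

Let $U^*$ and $f$ satisfy the assumptions of Lemma \ref{lem:plant}. For a vector $U$ with nonzero blocks, let $U^\natural$ be obtained by rescaling each block of $U^*$ to the norm $\|U_l\|$. Define
\[
\bar f(U,A)=\E f(O^{-1}\cdot A)\,,
\]
where $O$ is uniform among the block rotations that map $U^\natural$ to $U$. The function $\bar f$ is invariant in the sense of Lemma \ref{lem:Gred}. By equivariance,
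\[
\K_U\big(\bar f(U,\cdot)\big)=\K_{U^\natural}(f)\,,\qquad\R_U\big(\bar f(U,\cdot)\big)=\R_{U^\natural}(f)\,.
\]

Now take $U\sim\normal(0,D)$, so that $\|U^\natural-U^*\|/\sqrt n$ tends to zero exponentially. By Lemma \ref{lem:cont}, $\E\,\K_{U^\natural}(f)$ is appreciable. By Lemma \ref{lem:Gred}, so is $\E\,\R_{U^\natural}(f)$. Hence $\R_{U'}(f)$ is appreciable for some deterministic $U'$ with $\|U'-U^*\|=o(\sqrt n)$.

The reduction uses its input only through $B'$. Given $\theta$, the laws of $B'$ under $U'$ and under $U^*$ are Gaussian, with a common covariance $\succeq\tau^2I$ and means at distance $o(\sqrt n)$. By Lemma \ref{lem:cont}, $\R_{U^*}(f)$ is appreciable. This proves Lemma \ref{lem:plant}. \qed

\appendix

\section{Proof of Lemma \ref{lem:aug}}\label{app:Aug}

We start with (\ref{eq:der}). In a scalar Gaussian channel, the derivative of the minimum mean square error with respect to the signal-to-noise ratio is minus the expected square of the posterior variance \cite{GWSV11}. Applied conditionally on $S$, this is the first identity. The second is the law of total variance.

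For the third, $\Omega(\psi)$ is a Gaussian observation of $\zeta$ at signal-to-noise ratio $1/V-1/(\rho+\sigma^2)$. Thus the derivative of $\E v_{\sOut}$ in $\psi$ is $\E v_{\sOut}^2/V^2$, and
\[
J'(\psi)=-V^{-2}+2V^{-3}\,\E v_{\sOut}-V^{-4}\,\E v_{\sOut}^2=-\E\,\Gamma(v_{\sOut})^2\,.
\]
By Bayes' formula, posterior variances are continuous in probability as functions of the signal-to-noise ratio, including at zero. For $v_{\sOut}$ this continuity holds in $L^2$, because $\E v_{\sOut}^4\le\E\zeta^8$.

Consider now the augmented model. Given $X_0$ and $Z(s)=z$, the variable $X$ is Gaussian with mean $(X_0+\beta^2z)/(1+s\beta^2)$ and variance $\beta^2/(1+s\beta^2)$. Given $\xi$ and $\Omega=\omega$, the variable $\zeta$ is Gaussian with mean $(V\xi+\sigma^2\omega)/(V+\sigma^2)$ and variance $V\sigma^2/(V+\sigma^2)$. Given $S$ and $Y$, each of $X_0$ and $\xi$ is confined to an interval of length $2\Lambda$. Since $s_t\le\delta/\sigma^2$ and $\sigma^2\le V\le\sigma^2+\rho$, part $(b)$ follows.

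The function $\mmse$ is $C^1$, with strictly negative derivative. Also $J>0$, because $\xi$ is revealed with positive probability. By (\ref{eq:der}), $J$ is $C^1$ and $J'\le-J^2<0$. Hence $\T$ is strictly increasing, with values in $(0,\psi_0)$. It follows that $\psi_t$ decreases strictly to the largest fixed point of $\T$, and that $s_t$ increases strictly.

If $\psi_*>0$, choose $\psi>\psi_*-\ve$ with $\T(\psi)>\psi$ in the original model. Splitting the noise in two does not change $J$. Next, revealing a variable only on an event $F$ changes a conditional expectation $\E[f|{\cal G}]$, on $F^c$, into $\E[f{\bf 1}_{F^c}|{\cal G}]/\prob(F^c|{\cal G})$. For $f\in L^2$, the new conditional expectation therefore converges to the old one in probability as $\prob(F)\to0$, and in $L^2$ by uniform integrability. So the augmented $J$ and $\mmse$ converge pointwise to the original ones as $\Lambda\to\infty$. For $\mmse$ the convergence is locally uniform, by monotonicity. Thus $\T(\psi)>\psi$ persists for $\Lambda$ large and all $\delta'$ close to $\delta$. This gives $\psi_\infty>\psi$, and proves $(a)$.

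Finally, fix $\Lambda$. The fixed points of $\T$ are the solutions of $\mmse^{-1}(\psi)/J(\psi)=\delta'$. By Sard's theorem, we can choose $\delta'$ to be a regular value of this $C^1$ function. Then $\T'\ne1$ at every fixed point. Since $\T(\psi)<\psi$ for $\psi>\psi_\infty$, we conclude that $\T'(\psi_\infty)<1$. The formula in $(c)$ is the chain rule. \qed

\section{On Proposition \ref{prop:SE}}\label{app:SE}

For Lipschitz nonlinearities, state evolution \cite{JM13,CMW20,MWu24} gives convergence in $W_2$ of the joint empirical laws of the data and the iterates. Denote the limits of $x^k$, $z^k$, $\omega^k$, $g^k$ by $X_k$, $Z_k$, $\Omega_k$, $g_k$. The limit of $(Ax,\omega^0,\dots,\omega^t)$ is a centered Gaussian vector, independent of the noise, with the same second moments as $(X,X_0,\dots,X_t)$. Further $Z_k=a_kX+W_k$, where $(W_k)$ is a centered Gaussian vector independent of $(X,S)$, and $\E W_kW_l=\delta\,\E g_kg_l$. The coefficient $a_k$ is $\delta$ times the mean derivative of $g_k$ in $\zeta$.

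For the Bayes nonlinearities we identify these parameters by induction. The variables $X_k$ form a martingale, so $\E X_kX_l=\E X_kX=\rho-\psi_k$ for $k\le l$. Hence $\Omega_k=\Omega(\psi_k)$ jointly in law. The Brownian bridge formula gives $\E[\zeta-\Omega_l\,|\,\Omega_k,\zeta,Y]=(V_l/V_k)(\zeta-\Omega_k)$, and so
\[
\E g_kg_l=\E\{g_k(\zeta-\Omega_l)\}/V_l=\E\{g_k(\zeta-\Omega_k)\}/V_k=J(\psi_k)\,.
\]
Gaussian integration by parts gives $a_k=\delta J(\psi_k)=s_k$. Hence $Z_k=Z(s_k)$ jointly in law, and (\ref{eq:gram}) follows. The memory coefficients in (\ref{eq:AMP}) are the required ones, since $\partial_z\eta_t=v_{\sIn}$ and $\partial_\omega g_t=-\Gamma(v_{\sOut})$.

By Lemma \ref{lem:aug}$(b)$, our nonlinearities have linear growth and are uniformly Lipschitz in the iterates. They are only measurable in the data, namely in $(X_0,X)$ or in $\zeta$ and the channel randomness. Using Lusin's theorem and a partition of unity in the data, approximate them by jointly Lipschitz functions with the same Lipschitz constant in the iterates. The approximation can be made in mean square over the data, locally uniformly in the iterates.

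The input data are i.i.d. The output data are i.i.d.\ given $x$, with a law that converges in total variation. By the law of large numbers and $\|A\|\le C$, the exact and approximate iterations differ after $t$ steps by an arbitrarily small multiple of $\sqrt n$. The state evolution parameters also converge, because integration by parts expresses them without derivatives. The same approximation extends the convergence to the stated class of test functions.

\section{Proof of Lemma \ref{lem:source}}

We first write each $\nu\in\cC_R$ as a mixture of two centered laws, whose variances lie in a fixed finite set and whose densities are dominated by Gaussians of the same variance.

Put $b_0=1/(2R)$. Then $\nu=f*\varphi_{b_0^2}$ for a unique centered density $f$, whose variance $v_f$ lies in $[3/(4R^2),2R^2]$. Uniformly over $\nu$, we have $f\ge c$ on $[-3R,3R]$, and $f\le C\varphi_{3R^2}$ everywhere.

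Fix a small $\eta>0$. As $\pi$ ranges over $[\eta,2\eta]$, the number $(v_f-3R^2\pi)/(1-\pi)$ sweeps an interval of length at least $\eta R^2$. Let $\pi$ be the smallest value for which this number belongs to $\eta R^2{\mathbb Z}$. For $M>3R$, define
\[
f_2=\pi^{-1}f\,{\bf 1}_{[-M,M]^c}+q\,{\bf 1}_{[-3R,3R]}\,,\qquad f_1=\frac{f-\pi f_2}{1-\pi}\,.
\]
Here $q$ is the quadratic polynomial that gives $f_2$ mass $1$, mean $0$ and variance $3R^2$. The uniform law on $[-3R,3R]$ has these moments, so $q\to1/(6R)$ uniformly as $M\to\infty$. For $\eta$ small and then $M$ large, $f_1$ and $f_2$ are therefore centered probability densities.

The variance of $f_1$ belongs to $\eta R^2{\mathbb Z}$, and is within $O(\eta)$ of $v_f$. The density $f_1$ is bounded and supported in $[-M,M]$, and $f_2\le C\varphi_{3R^2}$. Each $f_i$ is thus at most $C$ times the Gaussian density of the same variance, with $C$ independent of $\nu$.

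Draw $j$ by a fair coin, then $\nu\sim\mu_j$, and then $i\in\{1,2\}$ with $\prob(i=2)=\pi$. Let $v$ be the variance of $f_i*\varphi_{b_0^2}$, and put $\ell=(j,\nu,v)$. Note that $\ell$ determines $i$. The variable $v$ takes finitely many values, and domination by a Gaussian is preserved by Gaussian convolution. Hence there are constants $r<1$ and $C>1$ with the following property. For every $\ell$, the law $f_i*\varphi_{b_0^2}$, rescaled to unit variance, is that of $r\zeta+\sqrt{1-r^2}Z$, where $\zeta$ has mean $0$, variance $1$ and a density $h_\ell\le C\varphi_1$.

We now define the channel. Given $\zeta\sim\normal(0,1)$, draw $\ell$ independently as above. Output $\ell$ with probability $h_\ell(\zeta)/(C\varphi_1(\zeta))$, and a blank otherwise. Every $\ell$ is accepted with probability $1/C$, and given the output $\ell$ the density of $\zeta$ is $h_\ell$. So $\zeta$ has conditional mean $0$ and variance $1$ given any nonblank label. By subtraction, the same holds given a blank. The generative exponent is thus at least three.

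In the single-index model, $\<a,\theta\>=r\zeta+\sqrt{1-r^2}Z'$ with $Z'$ standard Gaussian and independent of $(\zeta,\ell)$. This proves $(a)$.

For $(b)$, we have $\E[v|j,\nu]=\Var(\nu)$, so the constant $V$ in (\ref{eq:block}) equals $\sigma^2+\psi_\infty$. Also $v\le4R^2$ and $\E|v-\Var(\nu)|=O(\eta)$. Therefore $\kappa_1\kappa_2=\T'(\psi_\infty)+O(\eta)$, which is below one for small $\eta$ by Lemma \ref{lem:aug}$(c)$. \qed

\section{Proof of Lemma \ref{lem:amp}}

We first produce a subexponential list that contains a good estimate, and then select from it.

By rotating the samples at random, we may assume that the probability of success is the same for every $\theta$. Fix $\theta$. Let $F\in[0,1]$ be the probability of success as a function of the $k=O(d)$ samples, so that $\E F\ge e^{-o(d)}$. Let $T_\eta$ be the Markov operator that independently replaces each sample by a fresh one with probability $\eta$.

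The reverse hypercontractive inequality of Mossel, Oleszkiewicz and Sen \cite{MOS13} states that
\[
\|T_\eta F\|_q\ge\|F\|_p\qquad\mbox{whenever }q<p<1\mbox{ and }1-\eta\le\frac{1-p}{1-q}\,.
\]
It is stated for positive functions on finite product spaces. Its constants do not depend on the space, so it extends to bounded nonnegative measurable functions by approximation. Take $p=-q=\eta/2$, and note that $\|F\|_p\ge(\E F)^{1/p}$. Markov's inequality then shows that
\[
T_\eta F\ge(\E F/d)^{2/\eta}
\]
with probability at least $1-1/d$. If $\eta\to0$ slowly enough, the right-hand side is $e^{-o(d)}$.

The algorithm cannot generate fresh samples. It can generate \emph{null} samples, in which $a$ and $\ell$ are independent with the correct marginals. Let $T^0_\eta$ be the corresponding operator. By data processing, the $\chi^2$-divergence of a true sample from a null sample is at most $r^2/(1-r^2)$. By Cauchy--Schwarz,
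\[
(T_\eta F)^2\le\Big(1+\frac{\eta\,r^2}{1-r^2}\Big)^k\,T_\eta^0F\,.
\]
So $T_\eta^0F\ge e^{-o(d)}$ with probability tending to one. Run the algorithm $e^{o(d)}$ times, with independent null replacements. With probability tending to one, the resulting list contains a unit vector with $\<\htheta,\theta\>\ge c$.

For a unit vector $\htheta$ and a new sample, the law $\pi_q$ of $(\ell,\<a,\htheta\>)$ depends only on $q=\<\htheta,\theta\>$. The label is not independent of $a$, since otherwise success would be exponentially unlikely. The variable $\<a,\htheta\>$ equals $q\<a,\theta\>$ plus independent Gaussian noise. Comparing conditional characteristic functions shows that $\pi_q\ne\pi_0$ for $q\ne0$.

If $E$ is a dyadic rectangle, then $\pi_q(E)$ is continuous in $q$. By compactness, there are finitely many such rectangles $E_i$, and $c_1>0$, such that the score $\max_i|\pi_q(E_i)-\pi_0(E_i)|$ is at least $3c_1$ for all $q\in[c,1]$.

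Estimate the score of every candidate from $d$ new samples. By Hoeffding's inequality and a union bound over the list, all the estimates are accurate to within $c_1$, with probability tending to one. The candidate with the largest estimated score then has true score at least $c_1$. The score is continuous in $q$ and vanishes at $q=0$, so this candidate satisfies $|\<\htheta,\theta\>|\ge c'$. \qed

\end{document}
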